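# Ancient flows by small powers of the Gauss curvature in $\mathbb R^{n+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed convex ancient solutions to the flow by the $\alpha$-th power of the Gauss curvature in $\mathbb R^{n+1}$, where $n\ge2$ and $\alpha\le\frac12$. For $\alpha<\frac1{n+2}$ we classify them in terms of shrinkers. Each solution has a unique backward limit, and the solutions with a given limit are parametrized by its unstable eigenfunctions and by a dynamical system on its Jacobi fields. We determine exactly when the Jacobi fields contribute. Unlike in the plane, they can do so at the round sphere. For larger powers, we show that a cylinder $\mathcal C\times\mathbb R^m$ over a convex body is swept out by a closed ancient solution if and only if $\alpha>\frac1{m+1}$.

## 1. Introduction

Let $\Omega_t\subset\mathbb R^{n+1}$ be smooth strictly convex bodies. They form an $\alpha$-Gauss curvature flow ($\alpha$-GCF) if $\partial\Omega_t$ moves inward with speed $K^\alpha$, where $K$ is the Gauss curvature. In terms of the support function $u(z,t)$, $z\in\mathbb S^n$, the equation is
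$$u_t=-S[u]^{-\alpha},\qquad S[u]=\det(\nabla^2u+ug).\tag{1.1}$$
By Tso [27] and Chow [19], such a *smooth flow* shrinks to a point in finite time. Throughout, we assume
$$n\ge2,\qquad 0<\alpha\le\tfrac12,\qquad\text{and write }q=\tfrac1\alpha-1 .$$

A **closed ancient flow** is a family of convex bodies $\{\Omega_t\}_{t<0}$ which is, at each time, the Hausdorff limit of smooth flows $\{\Omega^i_t\}_{t_i\le t<0}$ that shrink to the origin at time $0$, where $t_i\to-\infty$. We also allow translates of such families in space and time. This covers smooth ancient solutions, and the generalized ones obtained by approximation as in [4].

The flow **sweeps out** the closure $\mathcal U$ of $\bigcup_t\Omega_t$, and it is **entire** if $\mathcal U=\mathbb R^{n+1}$. It is of **Type I** if the ratio of the largest to the smallest width of $\Omega_t$ stays bounded as $t\to-\infty$, and of **Type II** otherwise.

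In the plane, Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler [8] found closed ancient flows in a strip for $\frac12<\alpha<1$. For $\alpha<\frac13$, Choi and Sun [17] constructed ancient flows from the unstable eigenfunctions of each shrinker. In [18] they proved that there are no others. In particular, every such flow converges exponentially fast after rescaling. They also conjectured that entire Type II flows exist for $\frac13<\alpha\le\frac12$.

In higher dimensions, closed ancient flows have been classified for two powers. For the affine invariant power $\alpha=\frac1{n+2}$ they are ellipsoids, by Loftin and Tsui [23]. For $\alpha=1$, see Choi, Choi and Daskalopoulos [13] and the preprint [29]. Risa and Sinestrari [25] constructed ancient ovals for curvature speeds of degree greater than one. For $\alpha<\frac1{n+2}$, non-round shrinkers are constructed in [4, 6], and the translators in $\mathbb R^3$ are classified in [14]. Here we classify the closed ancient flows in this range in every dimension, and we locate the powers at which new kinds of ancient flows appear.

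We rescale by
$$\bar u(z,\tau)=e^\tau u(z,t),\qquad e^{-(1+n\alpha)\tau}=-(1+n\alpha)t,$$
which turns (1.1) into
$$\bar u_\tau=\bar u-S[\bar u]^{-\alpha}.\tag{1.2}$$
A **shrinker** is a smooth positive solution $h$ of $S[h]=h^{-1/\alpha}$ with $\nabla^2h+hg>0$. A flow is **asymptotic to** $h$ if $\bar u(\cdot,\tau)\to h$ smoothly as $\tau\to-\infty$. Translating the flow does not affect this property. Above the affine power, we will use the following result.

**Theorem 1.1** (Andrews–Guan–Ni [5], Brendle–Choi–Daskalopoulos [9]). *If $\alpha>\frac1{n+2}$, then $h=1$ is the only shrinker, and every smooth flow converges to a sphere after rescaling about its extinction point.*

Write $(b^{ij})$ for the inverse of $\nabla^2h+hg$. The linearization of (1.2) at $h$ is
$$\mathcal Lv=\alpha h\,b^{ij}(\nabla_i\nabla_jv+vg_{ij})+v .$$
It is self-adjoint for $(v_1,v_2)_h=\int v_1v_2h^{-1-1/\alpha}$. The **Morse index** $I$ of $h$ is the number of positive eigenvalues of $\mathcal L$. Shrinkers are the critical points of
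$$\mathcal J(u)=\frac1{n+1}\int_{\mathbb S^n}uS[u]+\frac1q\int_{\mathbb S^n}u^{-q},$$
which increases along (1.2). The Lyapunov–Schmidt reduction of $\mathcal J-\mathcal J(h)$ is an analytic function $f$ near $0\in\ker\mathcal L$; see (2.7). Our main result is the following.

**Theorem 1.2.** *Let $\alpha<\frac1{n+2}$.*

1. *Every closed ancient flow is smooth, strictly convex, of Type I, and asymptotic to a shrinker.*

2. *For each shrinker $h$ there is a homeomorphism $G$ of $\ker\mathcal L$ with*
$$G(\xi)=\xi+\alpha\nabla f(\xi)+O(|\xi||\nabla f(\xi)|)\quad\text{as }\xi\to0,$$
*such that the closed ancient flows asymptotic to $h$ are parametrized bijectively by*
$$(\xi,a)\in\mathcal S\times\mathbb R^I,\qquad\mathcal S=\{\xi:G^{-j}(\xi)\to0\text{ as }j\to\infty\}.$$
*The parameter $(0,0)$ gives the shrinker. For some $\delta>0$, two flows have the same $\xi$ if and only if their rescaled support functions differ by $O(e^{\delta\tau})$. If $\xi\ne0$, then*
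$$c|\tau|^{-1}\le\|\bar u(\cdot,\tau)-h\|_{C^{2,\beta}}\le C|\tau|^{-c}\quad\text{for }\tau\ll0,$$
*where $\beta\in(0,1)$ is fixed.*

3. *We have $\mathcal S=\{0\}$ if and only if $f\le0$ in a neighborhood of $0$.*

Thus the exponentially converging flows exhaust the list when $\ker\mathcal L=0$, and more generally when $f\equiv0$. Slowly converging solutions of geometric equations were constructed by Adams and Simon [1] and by Carlotto, Chodosh and Rubinstein [10], under a sign condition on the leading term of $f$. Choi and Hung [15] found a weaker condition which is necessary. The condition in Part (3) is necessary and sufficient. It shows that the exponential convergence proved in [18] is special to curves.

**Theorem 1.3.** *Let $\alpha<\frac1{n+2}$ and $h=1$. Then $I$ is the dimension of the space of spherical harmonics of degrees $l$ with $(l-1)(l+n)<1/\alpha$.*

1. *If $1/\alpha\neq(l-1)(l+n)$ for every $l$, then $\mathcal S=\{0\}$.*
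2. *If $1/\alpha=(l-1)(l+n)$ with $l\ge4$ even, then $\mathcal S\ne\{0\}$.*

For example, the $\frac1{18}$-GCF in $\mathbb R^3$ has ancient solutions which leave the sphere at a polynomial rate in $\tau$.

Our last theorem concerns the swept region. Its analogue for the mean curvature flow is due to Wang [28]. The power $\frac1{n+1}$ also appears in the work of Jian and Wang [22] on translators.

**Theorem 1.4.**

1. *If a closed ancient flow sweeps out $\mathcal C\times\mathbb R^m$, where $m\le n$ and $\mathcal C$ contains no line, then $\alpha>\frac1{m+1}$. In particular, all closed ancient flows are entire when $\alpha\le\frac1{n+1}$.*
2. *If $m\le n$ and $\alpha>\frac1{m+1}$, then for every convex body $\mathcal C\subset\mathbb R^{n+1-m}$ some closed ancient flow sweeps out $\mathcal C\times\mathbb R^m$.*
3. *If $\frac1{n+2}<\alpha\le\frac12$, then there is a smooth strictly convex entire closed ancient flow of Type II.*

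**Remark 1.5.** Part (3) shows that the Type I conclusion of Theorem 1.2 fails for every $\alpha\in(\frac1{n+2},\frac12]$. It is the higher dimensional form of the existence statement conjectured in [18]. By Parts (1) and (2), slabs occur exactly when $\alpha>\frac1{n+1}$.

We do not classify the shrinkers themselves, nor the Type II flows. We also leave open whether $\mathcal C$ can be unbounded in Part (1), and the sign of $f$ at the sphere for odd $l$.

Section 2 estimates the lifetime of a convex body and identifies the backward limits. Section 3 classifies the flows with a given limit. Section 4 proves Theorem 1.4.

## 2. Backward limits of ancient solutions

Integrals without a domain are taken over $\mathbb S^n$, and $A\asymp B$ means $cB\le A\le CB$. We extend $u$ and the speed $F=-u_t$ homogeneously of degree one. Except in Section 3, flows are translated as in the definition above, so that $u\ge0$.

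For a convex body $\Omega$, let $w(z)=u(z)+u(-z)$ be its width, and put $D=\{z\in\mathbb R^{n+1}:w(z)\le1\}$. We define
$$W(\Omega)=\int w^{-q}=q\int_D|z|^{q-n-1}dz.\tag{2.1}$$

The next proposition determines the lifetime of a body up to constants that do not depend on its shape. The monotone quantity in it is the entropy of [3, 5].

**Proposition 2.1.** *Let $\Omega_t$ be a smooth flow shrinking to the origin at time $0$, or a closed ancient flow. With constants depending only on $n$ and $\alpha$,*
$$|\Omega_t|\asymp|t|^{1/\alpha}W(\Omega_t),\qquad\int u(\cdot,t)^{-q}\le CW(\Omega_t),\tag{2.2}$$
$$|\Omega_s|^{\frac q{n+1}}W(\Omega_s)\le C|\Omega_t|^{\frac q{n+1}}W(\Omega_t)\qquad\text{for }s\le t.\tag{2.3}$$
*For a smooth flow, $N=|\Omega_t|^{\frac q{n+1}}\int u^{-q}$ is nondecreasing, and it is constant only if the flow is homothetic.*

*Proof.* The estimates pass to Hausdorff limits, the second one by Fatou's lemma. So we assume that the flow is smooth. Put $Z=\int u^{-q}$ and $V=\int uS=(n+1)|\Omega_t|$. Hölder's inequality gives
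$$Z'=q\int u^{-1/\alpha}S^{-\alpha}\ge qZ^{1+\alpha}V^{-\alpha},\qquad-|\Omega_t|'=\int S^{1-\alpha}\le V^{1-\alpha}Z^\alpha.\tag{2.4}$$
Hence $N'\ge0$. Equality forces $Su^{1/\alpha}$ to be independent of $z$, which means that the flow is homothetic.

The first inequality in (2.4) gives $(Z^{-\alpha})'\le-c|\Omega_t|^{-\alpha}$ on $[t,0)$. Integrating, we obtain
$$|t|^{1/\alpha}Z(t)\le C|\Omega_t|.\tag{2.5}$$

A translate of $-\Omega$ lies in $(n+1)\Omega$, so $\int wS\le C|\Omega|$. Using $w$ in place of $u$ in the second inequality of (2.4), we get
$$-|\Omega_s|'\le C|\Omega_s|^{1-\alpha}W(\Omega_s)^\alpha .$$
Let $s\ge t$ satisfy $|\Omega_s|\ge\frac12|\Omega_t|$. Since $\Omega_s\subset\Omega_t$, putting $\Omega_t$ in John position shows that $w(\cdot,s)\ge cw(\cdot,t)$. Thus $W(\Omega_s)\le CW(\Omega_t)$, and the volume needs time at least $c(|\Omega_t|/W(\Omega_t))^\alpha$ to halve. Therefore
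$$|\Omega_t|\le C|t|^{1/\alpha}W(\Omega_t).$$
Since $W\le Z$, this and (2.5) prove (2.2). Now (2.3) follows from $N'\geq 0$ and $Z\asymp W$. ∎

By Chow's Harnack inequality [20], $(t-t_i)^{\frac{n\alpha}{1+n\alpha}}F(z,t)$ is nondecreasing in $t$ for a smooth flow starting at $t_i$. Consequently
$$\frac{u(z,s)-u(z,t)}{2(t-s)}\le F(z,t)\le\frac{4\,(u(z,t)-u(z,t/2))}{|t|}\qquad\text{for }\tfrac{t_i}2\le s<t<0.\tag{2.6}$$

**Lemma 2.2.** *Let $\{\Omega^i_t\}_{t_i\le t<0}$ be smooth flows shrinking to the origin at time $0$, with $t_i\to-\infty$. If $\operatorname{diam}\Omega^i_t$ is bounded in $i$ for each $t$, then a subsequence converges to a closed ancient flow.*

*Proof.* By (2.6), the support functions are uniformly Lipschitz on compact time intervals. By (2.2), $|\Omega^i_t|\ge c|t|^{1/\alpha}(\operatorname{diam}\Omega_t^i)^{-q}$, so the limit sets have interior points. ∎

**Lemma 2.3.** *An entire closed ancient flow is smooth and strictly convex. If $\bar u\asymp1$ for $\tau\ll0$, then $\nabla^2\bar u+\bar ug\asymp g$ and each derivative of $\bar u$ is bounded for $\tau\ll0$.*

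*Proof.* Fix $t<0$ and choose $s<t$ with $\min u(\cdot,s)\ge2\max u(\cdot,t)$. By (2.6), the approximating flows satisfy $F\asymp1$ on $[t,t/4]$, uniformly for large $i$.

The function $-(\det r)^{-\alpha}$ is concave on positive matrices. Hence the matrix $r=\nabla^2u+ug$ of an approximating flow satisfies
$$\partial_tr_{ij}\le\alpha F(r^{-1})^{kl}\nabla_k\nabla_lr_{ij}+(n\alpha-1)Fg_{ij}-\alpha F\operatorname{tr}(r^{-1})\,r_{ij}.$$
Let $\rho$ be the maximum over $\mathbb S^n$ of the largest eigenvalue of $r$. Since $\det r\asymp1$, we have $\operatorname{tr}(r^{-1})\ge c\rho^{1/(n-1)}$ where the maximum is attained. Thus $\rho'\le C-c\rho^{n/(n-1)}$.

This bounds $\rho$ on $[3t/4,t/4]$ independently of its initial value, and so $r\asymp g$ there. The Evans–Krylov and Schauder estimates bound all derivatives on $[t/2,t/4]$, and these bounds pass to the limit.

If $\bar u\asymp1$, we can take $s=\Lambda t$ with $\Lambda$ fixed. The estimates are then uniform after rescaling. ∎

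Now fix a shrinker $h$. Let $X=C^{2,\beta}(\mathbb S^n)$ and $X_0=\ker\mathcal L$, and let $P_0$ be the orthogonal projection onto $X_0$. The gradient of $\mathcal J$ for $(\cdot,\cdot)_h$ is the analytic map
$$\mathcal M(u)=h^{1+1/\alpha}\big(S[u]-u^{-1/\alpha}\big),\qquad\mathcal M'(h)=\alpha^{-1}\mathcal L .$$
By the implicit function theorem, each small $\xi\in X_0$ determines a unique small $\psi(\xi)=\xi+O(|\xi|^2)$ with $P_0\psi(\xi)=\xi$ and $\mathcal M(h+\psi(\xi))\in X_0$. We set
$$f(\xi)=\mathcal J(h+\psi(\xi))-\mathcal J(h).\tag{2.7}$$
Then $f$ is analytic, $f=O(|\xi|^3)$, and $\nabla f(\xi)=\mathcal M(h+\psi(\xi))$. By the mean value theorem, for $u$ near $h$,
$$u-S[u]^{-\alpha}=\mu\,\mathcal M(u)\qquad\text{with }\|\mu-\alpha\|_{C^\beta}\le C\|u-h\|_X.\tag{2.8}$$

The next lemma is the argument of Simon [26], which Andrews [3] applied to these flows forward in time.

**Lemma 2.4.** *There are a neighborhood $\mathcal O\subset X$ of $h$ and $\theta\in(0,\frac12)$ with the following property. Suppose that a solution of (1.2) stays in $\mathcal O$ on $[\tau_1,\tau_2]$, and that $e=\mathcal J(\bar u)-\mathcal J(h)$ satisfies $e(\tau_1)\ge0$. Then*
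$$e'\ge ce^{2-2\theta},\qquad\|\bar u(\tau_2)-\bar u(\tau_1)\|_h\le Ce(\tau_2)^\theta.\tag{2.9}$$

*Proof.* Let $v\in X$ be small, and put $\xi=P_0v$ and $\varepsilon=\|\mathcal M(h+v)\|_h$. The difference $\mathcal M(h+v)-\mathcal M(h+\psi(\xi))$ is a second order operator applied to $v-\psi(\xi)\in X_0^\perp$. Its coefficients are uniformly close to those of $\alpha^{-1}\mathcal L$. Projecting onto $X_0^\perp$ gives $\|v-\psi(\xi)\|_{H^2}\le C\varepsilon$. Hence
$$|\nabla f(\xi)|\le C\varepsilon,\qquad|\mathcal J(h+v)-\mathcal J(h)-f(\xi)|\le C\varepsilon^2 .$$
The Łojasiewicz inequality $|f|^{1-\theta}\le C|\nabla f|$ now yields $|\mathcal J(h+v)-\mathcal J(h)|^{1-\theta}\le C\varepsilon$.

By (2.8), $e'\asymp\|\mathcal M(\bar u)\|_h^2\asymp\|\bar u_\tau\|_h^2$. This gives the first inequality, and also $(e^\theta)'\ge c\|\bar u_\tau\|_h$ where $e>0$. On an interval where $e=0$ the solution is stationary. Integration gives the second inequality. ∎

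**Proposition 2.5.** *A closed ancient flow with $\bar u\asymp1$ for $\tau\ll0$ is asymptotic to a shrinker $h$, and $\|\bar u-h\|_X\le C|\tau|^{-c}$.*

*Proof.* By Lemma 2.3, the functions $\bar u(\tau)$, $\tau\ll0$, are precompact in $C^\infty$, and the nondecreasing function $\mathcal J(\bar u)$ is bounded. Choose $\tau_i\to-\infty$ along which $\frac d{d\tau}\mathcal J\to0$ and $\bar u(\tau_i)$ converges. The limit $h$ is a shrinker, and $e(\tau)\downarrow0$ as $\tau\to-\infty$.

By precompactness, there is $\varepsilon>0$ such that $\|\bar u(\tau)-h\|_h\le\varepsilon$ implies $\bar u(\tau)\in\mathcal O$. Fix $\tau_*$ with $Ce(\tau_*)^\theta\le\varepsilon/2$. For large $i$, (2.9) keeps the solution within distance $\varepsilon$ of $h$ on $[\tau_i,\tau_*]$. Letting $i\to\infty$ gives
$$\|\bar u(\tau)-h\|_h\le Ce(\tau)^\theta\le C|\tau|^{-\theta/(1-2\theta)},$$
where we integrated the first inequality of (2.9). Interpolation completes the proof. ∎

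*Proof of Theorem 1.2 Part (1).* Here $q>n+1$. As in the planar argument of [18], the entropy then controls the shape backward in time.

Let $R=1/\min_{\mathbb S^n}w$, and take $z_0\in D$ with $|z_0|=R$. The body $D$ contains $\frac34z_0+\frac14D$, on which $|z|\ge R/2$. By John's lemma, $|D||\Omega|\asymp1$ and $|\Omega|\ge c(\max w)(\min w)^n$. So (2.1) gives
$$|\Omega|^{\frac q{n+1}}W(\Omega)\ge c\big(|\Omega|R^{n+1}\big)^{\frac{q-n-1}{n+1}}\ge c\Big(\frac{\max w}{\min w}\Big)^{\frac{q-n-1}{n+1}} .$$
By (2.3), the flow is of Type I. Then (2.2) shows that $d=\operatorname{diam}\Omega_t\asymp|t|^{1/(1+n\alpha)}$ and $\int(u/d)^{-q}\le C$ for $t\le-1$. Since $u/d$ is $1$-Lipschitz and $q>n$, we get $u\ge cd$. Thus $\bar u\asymp1$, and Lemma 2.3 and Proposition 2.5 apply. ∎

## 3. Classification of ancient solutions

Fix a shrinker $h$. Split $X=X_+\oplus X_0\oplus X_-$ according to the sign of the eigenvalues of $\mathcal L$, with projections $P_+,P_0,P_-$. We identify $X_+$ with $\mathbb R^I$. Choose $\delta>0$ such that
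$$\|e^{j\mathcal L}P_-\|+\|e^{-j\mathcal L}P_+\|\le Ce^{-2\delta j}\qquad\text{for }j\ge0.$$

By the implicit function theorem in parabolic Hölder spaces, (1.2) has a solution on $[0,1]$ with initial value $h+v$ for small $v\in X$, and it depends smoothly on $v$. Write its value at time $1$ as $h+e^{\mathcal L}v+\mathcal R(v)$. Then $\mathcal R(0)=0$ and $\|\mathcal R'(v)\|\le C\|v\|$.

We compose $\mathcal R$ with the radial retraction onto a small ball $B\subset X$, and keep the notation. Then $\mathcal R$ is defined on all of $X$, with as small a Lipschitz constant as we wish. An *orbit* is a sequence with $x_{j+1}=\Theta(x_j)$, where $\Theta=e^{\mathcal L}+\mathcal R$.

The orbits $(x_j)_{j\le0}$ which tend to $0$ as $j\to-\infty$ correspond bijectively to the closed ancient flows asymptotic to $h$. Indeed, such an orbit is determined by its tail, which lies in $B$. The tail defines a smooth solution of (1.2) with $\bar u(j)=h+x_j$ for $j\ll0$, and the corresponding flow continues uniquely until it shrinks to a point. Conversely, each flow asymptotic to $h$ gives such a tail.

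The next lemma is a form of the center manifold and unstable foliation theorems; see [11]. Its second part, applied to the zero orbit, corresponds to the contraction mapping constructions of [16, 17].

**Lemma 3.1.** *If $B$ is small enough, the following hold.*

1. *For each $\xi\in X_0$ there is a unique orbit $(x_j)_{j\in\mathbb Z}$ with $P_0x_0=\xi$ and $x_j=O(e^{\delta|j|})$. It has the form $x_j=\chi(G^j\xi)$, where $\chi:X_0\to X$ is Lipschitz, $\chi(0)=0$, and $G$ is a bi-Lipschitz homeomorphism of $X_0$.*
2. *For each orbit $(x_j)_{j\le0}$ and each $a\in X_+$, there is a unique orbit $(x'_j)_{j\le0}$ with $x_j'-x_j=O(e^{\delta j})$ and $P_+(x_0'-x_0)=a$. It is a Lipschitz function of $a$.*
3. *For each bounded orbit $(x_j)_{j\le0}$ there is a unique $\xi$ with $x_j-\chi(G^j\xi)=O(e^{\delta j})$.*

*Proof.* Consider the linear equation $y_{j+1}-e^{\mathcal L}y_j=g_j$ in three settings:

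- (i) $j\in\mathbb Z$, with the norm $\sup e^{-\delta|j|}\|y_j\|$ and $P_0y_0$ prescribed;
- (ii) $j\le0$, with the norm $\sup e^{-\delta j}\|y_j\|$ and $P_+y_0$ prescribed;
- (iii) $j\in\mathbb Z$, with the norm $\sup e^{-\delta j}\|y_j\|$ and nothing prescribed.

In each case there is a unique solution, bounded by a constant times the data. It is given by Duhamel's formula. The $X_-$ component is always summed from $-\infty$. The $X_0$ component is summed from $0$ in (i) and from $-\infty$ otherwise. The $X_+$ component is summed from $0$ in (ii) and from $+\infty$ otherwise.

The contraction mapping theorem in setting (i), with $g_j=\mathcal R(y_j)$, gives the orbit in Part (1) and its Lipschitz dependence on $\xi$. Put $\chi(\xi)=x_0$ and $G(\xi)=P_0x_1$. Applying uniqueness to shifted orbits gives $G^{-1}(\xi)=P_0x_{-1}$ and $x_j=\chi(G^j\xi)$.

For Part (2), use setting (ii) with $g_j=\mathcal R(x_j+y_j)-\mathcal R(x_j)$.

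For Part (3), set $x_j=0$ for $j>0$, and use setting (iii) with
$$g_j=\mathcal R(x_j+y_j)-\mathcal R(x_j)+\big(\Theta(x_j)-x_{j+1}\big).$$
The last term vanishes unless $j=0$. The sequence $y$ solves this problem exactly when $x+y$ is an orbit as in Part (1) and $y_j=O(e^{\delta j})$ as $j\to-\infty$. ∎

To decide whether $\mathcal S$ is trivial, we compare $\chi$ with $\psi$. It is important that the error is controlled by $\nabla f$, and not merely by a power of $|\xi|$.

**Lemma 3.2.** *For small $\xi$,*
$$G(\xi)=\xi+\alpha\nabla f(\xi)+O(|\xi||\nabla f(\xi)|),\tag{3.1}$$
$$\mathcal J(h+\chi(\xi))-\mathcal J(h)=f(\xi)+O(|\nabla f(\xi)|^2).\tag{3.2}$$

*Proof.* Write $\psi=\psi(\xi)$, $\chi=\chi(\xi)$ and $\zeta=\nabla f(\xi)$. Let $h+\psi+y(\tau)$ solve (1.2) on $[0,1]$ with $y(0)=0$. In the parabolic $C^{2,\beta}$ norm, $\|y\|\le C|\xi|$. By (2.8),
$$y_\tau=\mathcal Ly+\alpha\zeta+E,\qquad\|E\|_{C^\beta}\le C|\xi|(\|y\|+|\zeta|).$$
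Schauder estimates give first $\|y\|\le C|\zeta|$. Since $\mathcal L\zeta=0$, they then give $y=\alpha\tau\zeta+O(|\xi||\zeta|)$. Hence
$$\Theta(\psi)=\psi+\alpha\zeta+O(|\xi||\zeta|).\tag{3.3}$$

So the constant sequence $\psi$ is an orbit up to an error $O(|\zeta|)$, and $P_0\psi=P_0\chi$. The estimate in setting (i), applied to $\chi(G^j\xi)-\psi$, yields
$$\|\chi-\psi\|_X\le C|\zeta| .$$
Since $\mathcal M(h+\psi)=\zeta$, Taylor's formula gives (3.2). Finally,
$$G(\xi)-\xi=P_0\mathcal R(\chi)=P_0\mathcal R(\psi)+O(|\xi||\zeta|),$$
and $P_0\mathcal R(\psi)=P_0(\Theta(\psi)-\psi)$. Thus (3.1) follows from (3.3). ∎

*Proof of Theorem 1.2 Part (2).* By Lemma 3.1 (3), an orbit tending to $0$ is exponentially close to $\chi(G^j\xi)$ for a unique $\xi$, which must lie in $\mathcal S$. By Lemma 3.1 (2), the orbits with a given $\xi\in\mathcal S$ are parametrized bijectively by $a\in X_+$. Estimates at integer times extend to all $\tau\ll0$ by Lipschitz dependence on initial data.

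Let $0\ne\xi\in\mathcal S$ and $\xi_j=G^{-j}\xi$. By (3.1), $|\xi_{j-1}|\le|\xi_j|+C|\xi_j|^2$ for large $j$. So $|\xi_j|^{-1}\le|\xi_{j-1}|^{-1}+C$, and $|\xi_j|\ge c/j$. This proves the lower bound on the rate. The upper bound is in Proposition 2.5. ∎

*Proof of Theorem 1.2 Part (3).* Suppose first that $f\le0$ near $0$. For small $\xi\neq0$, take $M=C|\xi|$ with $|\nabla^2f|\le M$ on the ball of radius $2|\xi|$. The point $\xi+M^{-1}\nabla f(\xi)$ lies in this ball, so
$$0\ge f\big(\xi+M^{-1}\nabla f(\xi)\big)\ge f(\xi)+\frac{|\nabla f(\xi)|^2}{2M}.$$
Thus $|\nabla f|^2\le C|\xi||f|$, and (3.2) gives $\mathcal J(h+\chi(\xi))\le\mathcal J(h)$ for small $\xi$. On the other hand, a solution asymptotic to $h$ has $\mathcal J\ge\mathcal J(h)$, with equality only while it equals $h$. Hence $\mathcal S=\{0\}$.

Now suppose that $f$ takes positive values arbitrarily close to $0$.

**Claim.** There are $\xi_i\to0$ with $\mathcal J(h+\chi(\xi_i))>\mathcal J(h)$.

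Otherwise, (3.2) gives $|\nabla\sqrt f|\ge c$ on $\{f>0\}$ near $0$. Given a small $s>0$, start at a point with $f>0$ and $|\xi|\le s$, and follow the gradient line of $f$ for length $s$. We reach a point with $|\xi|\le2s$ and $f\ge c^2s^2$. This contradicts $f=O(|\xi|^3)$ and proves the claim.

We now adapt an argument for analytic gradient flows in finite dimensions; compare [24]. Fix a small $\rho>0$, and let $\bar u_i$ solve (1.2) with initial value $h+\chi(\xi_i)$. Let $j_i$ be the first positive integer with $|G^{j_i}\xi_i|\ge\rho$. Up to time $j_i$ the solution stays in $\mathcal O$, and $\bar u_i(j)=h+\chi(G^j\xi_i)$.

The time $j_i$ is finite, since otherwise the first inequality of (2.9) would make $\mathcal J(\bar u_i)$ unbounded. Also $j_i\to\infty$, since $G$ is Lipschitz and $\xi_i\to0$. The second inequality of (2.9) gives
$$\|\bar u_i(\tau)-h\|_h\le C|\xi_i|+C\big(\mathcal J(\bar u_i(\tau))-\mathcal J(h)\big)^\theta\qquad\text{for }0\le\tau\le j_i .$$

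Along a subsequence, $G^{j_i}\xi_i\to\xi\neq0$. Then $\bar u_i(\cdot+j_i)$ converges to a solution $\bar u$ in $\mathcal O$ on $(-\infty,0]$ which satisfies
$$\bar u(j)=h+\chi(G^j\xi),\qquad e\ge0,\qquad\|\bar u-h\|_h\le Ce^\theta .$$
Since $e'\ge ce^{2-2\theta}$, we have $e\to0$ as $\tau\to-\infty$. Therefore $G^{-j}\xi\to0$, and $\xi\in\mathcal S\setminus\{0\}$. ∎

*Proof of Theorem 1.3.* At $h=1$ we have $\mathcal L=\alpha(\Delta+n)+1$. Its eigenvalue on spherical harmonics of degree $l$ is $1-\alpha(l-1)(l+n)$. This gives the index and Part (1).

For Part (2), put $\lambda=l(l+n-1)$, so that $q+1=\lambda-n$. Let $\Delta\xi=-\lambda\xi$. The cubic term of $f(\xi)$ is that of $\mathcal J(1+\xi)$, namely
$$f_3(\xi)=\frac13\int\xi\,\sigma_2(\nabla^2\xi+\xi g)-\frac{(\lambda-n)(\lambda-n+1)}6\int\xi^3,$$
where
$$\sigma_2(\nabla^2\xi+\xi g)=\tfrac12\big((\Delta\xi)^2-|\nabla^2\xi|^2\big)+(n-1)\xi\Delta\xi+\tfrac{n(n-1)}2\xi^2 .$$
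Integration by parts and Bochner's formula give
$$\int\xi|\nabla\xi|^2=\frac\lambda2\int\xi^3,\qquad\int\xi|\nabla^2\xi|^2=\Big(\frac\lambda2-n+1\Big)\frac\lambda2\int\xi^3 .$$
Substituting, we find
$$f_3(\xi)=-\frac{\lambda(\lambda-2n-2)}{24}\int\xi^3 .$$
The coefficient is nonzero for $l\ge3$.

Take for $\xi$ the zonal harmonic given by the Gegenbauer polynomial $C_l^{(n-1)/2}$. Since $n\ge2$, Dougall's formula [7, Section 6.8] expresses its square as a combination of $C^{(n-1)/2}_0,C^{(n-1)/2}_2,\dots,C^{(n-1)/2}_{2l}$ with strictly positive coefficients. Hence $\int\xi^3>0$ when $l$ is even. So $f$ changes sign near $0$, and Theorem 1.2 (3) applies. ∎

## 4. Regions swept by ancient solutions

We write $k=n+1-m$, and split vectors as $z=z'+z''$ with $z'\in\mathbb R^k$ and $z''\in\mathbb R^m$.

*Proof of Theorem 1.4 Part (1).* Suppose that $\gamma=\frac1\alpha-m-1\ge0$. We take $t\le-2$ and let the constants depend on the flow.

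Since $\mathcal C$ contains no line, its support function is finite on an open cone in $\mathbb R^k$. Hence $u(z',t)\le C$ on a compact set $E\subset\mathbb S^{k-1}$ of positive measure, where we use counting measure if $k=1$. Put $\omega(z',t)=u(z',t)-u(z',t/2)\geq0$. Then
$$\sum_{j\ge1}\omega(z',-2^j)\le C\qquad\text{for }z'\in E.\tag{4.1}$$
We will contradict this.

Subadditivity of support functions and $\Omega_{t/2}\subset\Omega_t$ give
$$u(z'+z'',t)-u(z'+z'',t/2)\le\omega(z',t)+w(z'',t).$$
For a smooth flow, $|\partial\Omega_t|=\int F^{-1/\alpha}$. Applying (2.6) to the approximating flows and using Fatou's lemma, we get
$$|\partial\Omega_t|\ge c|t|^{1/\alpha}\int_E\int_{|z''|\le1}\big(\omega(z',t)+w(z'',t)\big)^{-1/\alpha}dz''dz' .$$
Let $V_t$ be the $m$-dimensional volume of $D_t\cap\mathbb R^m$, where $D_t=\{w(\cdot,t)\le1\}$. Since $\Omega_t$ contains a fixed ball, $D_t$ lies in a fixed ball. Restricting the inner integral to $\{w(z'',t)\le c\,\omega\}$ gives
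$$|\partial\Omega_t|\ge c|t|^{1/\alpha}V_t\int_E\omega^{-\gamma-1}dz' .$$
The fixed inner ball also gives $|\partial\Omega_t|\le C|\Omega_t|$. By (2.2), we conclude that
$$\int_E\omega^{-\gamma-1}dz'\le C\,\frac{W(\Omega_t)}{V_t}.\tag{4.2}$$

By (2.1), $W(\Omega_t)=q\int_{D_t}|z|^{\gamma-k}dz$. As $D_t$ is convex and symmetric, Brunn's theorem shows that its slices parallel to $\mathbb R^m$ have volume at most $V_t$. If $\gamma>0$, then $|z|^{\gamma-k}\le C+|z'|^{\gamma-k}$ is integrable in $z'$, and so $W(\Omega_t)\le CV_t$.

If $\gamma=0$, then $m\ge1$. Split the integral at $|z'|=\varepsilon\le\frac12$, and use $|z|^{-k}\le|z'|^{\frac12-k}|z''|^{-\frac12}$ on the inner part. This gives
$$W(\Omega_t)\le CV_t\log\tfrac1\varepsilon+C\varepsilon^{1/2}.$$
Since $W(\Omega_t)$ is bounded, (2.2) gives $\operatorname{diam}\Omega_t\le C|\Omega_t|\le C|t|^{1/\alpha}$, and hence $V_t\ge c|t|^{-m/\alpha}$. The choice $\varepsilon=|t|^{-2m/\alpha}$ yields $W(\Omega_t)\le CV_t\log|t|$.

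In both cases, (4.2) and Jensen's inequality imply $\int_E\omega(z',-2^j)\,dz'\ge c/j$. This contradicts (4.1).

Finally, every closed convex proper subset of $\mathbb R^{n+1}$ has the form $\mathcal C\times\mathbb R^m$ as in the statement, up to a rotation. This proves the last assertion. ∎

For the converse, we show that a long body loses very little of its cross section while its length is halved. Fix a convex body $\mathcal C\subset\mathbb R^k$ and $\alpha>\frac1{m+1}$. Consider a smooth flow in $\mathcal C\times\mathbb R^m$ which is invariant under $O(m)$ and shrinks to a point at time $0$. Define
$$A(t)=|\Omega_t\cap\{x''=0\}|,\qquad L(t)=\max_{\Omega_t}|x''|,\qquad\eta=\frac{(m+1)\alpha-1}{1+m\alpha}\in(0,1).$$

**Lemma 4.1.** *There are constants $L_0$ and $C$, depending only on $n,\alpha,\mathcal C$, with the following property. If $A(s)\ge\frac12|\mathcal C|$ and $\ell=L(s)\ge L_0$, then*
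$$C^{-1}\ell^{1+(m-1)\alpha}\le|s|\le C\ell^{1+(m-1)\alpha},\tag{4.3}$$
*and $A(t)\ge A(s)-C\ell^{-\eta}$ whenever $t\ge s$ and $L(t)\ge\ell/2$.*

*Proof.* By symmetry and convexity, the section of the body over $x''$ has volume between $(1-|x''|/L)^kA$ and $A$. At time $s$ we therefore have $|\Omega_s|\asymp\ell^m$. Symmetry also gives $w(z)\asymp|z'|+\ell|z''|$. Since $q<m$, the function $|z''|^{-q}$ is integrable on $\mathbb S^n$, and so $W(\Omega_s)\asymp\ell^{-q}$. Now (2.2) gives (4.3).

Put $\rho=\ell^{1-\eta}$, which lies in $[1,\ell/4]$ if $L_0$ is large, and let $Q=\{|x''|\le\rho\}$. Fix a time at which $L\ge\ell/2$. Let $z$ be the normal at a point $x\in\partial\Omega\cap Q$, with $z''\ne0$. Choose $y\in\Omega$ with $y''=Lz''/|z''|$. Then
$$0\ge\langle y-x,z\rangle\ge\tfrac\ell4|z''|-\operatorname{diam}\mathcal C .$$
So the Gauss image of $\partial\Omega\cap Q$ has measure at most $C\ell^{-m}$. The area of $\partial\Omega\cap Q$ is at most $C\rho^m$. By Hölder's inequality,
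$$-\frac d{dt}|\Omega_t\cap Q|=\int_{\partial\Omega_t\cap Q}K^\alpha\le C\ell^{-m\alpha}\rho^{m(1-\alpha)}.$$
Integrate from $s$ to $t$, use (4.3), and divide by the volume of the ball of radius $\rho$ in $\mathbb R^m$. We obtain
$$A(t)\ge(1-\rho/\ell)^kA(s)-C(\rho\ell)^{-m\alpha}\ell^{1+(m-1)\alpha}.$$
By the choice of $\eta$, both losses are $O(\ell^{-\eta})$. ∎

*Proof of Theorem 1.4 Part (2).* Start the flow from smooth strictly convex $O(m)$-invariant bodies in $\mathcal C\times\mathbb R^m$ with $L\ge i$ and $A\ge|\mathcal C|-1/i$. Shift time so that each flow ends at $0$.

Apply Lemma 4.1 each time $L$ is halved. The losses form a geometric series. After enlarging $L_0$, we find by induction that, for large $i$,
$$A(t)\ge|\mathcal C|-\tfrac1i-CL(t)^{-\eta}\ge\tfrac12|\mathcal C|\qquad\text{as long as }L(t)\ge L_0.\tag{4.4}$$
Hence (4.3) holds at all these times. It follows that the initial times tend to $-\infty$, that $L(t)$ is bounded in $i$ for each $t$, and that $L(t)\asymp|t|^{1/(1+(m-1)\alpha)}$ for $t\le-C$.

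The extinction points lie in $\mathcal C\times\{0\}$ and converge along a subsequence. By Lemma 2.2, we obtain a closed ancient flow in $\mathcal C\times\mathbb R^m$. By (4.4), its central sections exhaust the interior of $\mathcal C$, while $L(t)\to\infty$. By symmetry and convexity, it sweeps out $\mathcal C\times\mathbb R^m$. ∎

*Proof of Theorem 1.4 Part (3).* We use the limiting construction of ancient ovals; see [12, 21, 25]. Start the flow from the ellipsoid with semi-axes $i,1,\dots,1$, where $i>2$. It is invariant under $O(1)\times O(n)$.

Let $\sigma$ exchange the coordinates $z_1$ and $z_2$. The function $u-u\circ\sigma$ solves a linear parabolic equation. By symmetry it vanishes on the boundary of $\{z_1>|z_2|\}$, and initially it is nonnegative in this set. Therefore $u(e_1,t)\ge u(e_2,t)$ at all times.

By Theorem 1.1, the ratio $u(e_1,t)/u(e_2,t)$ tends to $1$ at extinction. Rescale and shift time so that the ratio equals $2$ at time $-1$ and the flow ends at time $0$. By (2.2), $u(\cdot,-1)\asymp1$ uniformly in $i$. For $t\le-1$ the bodies then contain a fixed ball, so
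$$\operatorname{diam}\Omega^i_t\le C|\Omega^i_t|\le C|t|^{1/\alpha}.$$
The initial diameters are at least $ci$, so the initial times tend to $-\infty$. Lemma 2.2 gives a closed ancient flow which is not round at time $-1$.

Since $\alpha\le\frac12$, Part (1) shows that its swept region contains a plane. By symmetry, $u(e_1,t)\ge u(e_2,t)\to\infty$ as $t\to-\infty$. Thus the flow is entire, and it is smooth and strictly convex by Lemma 2.3.

Suppose that it is of Type I. Symmetry and (2.2) give $\bar u\asymp1$. By Proposition 2.5 and Theorem 1.1, the rescaled flow converges to a sphere centered at the origin both as $t\to-\infty$ and as $t\to0$. So the scale invariant quantity $N$ in Proposition 2.1 is constant. The flow is then homothetic, hence round, which is a contradiction. ∎
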